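\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,enumitem,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oK}{\overline K}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}

\title{The Fibration Method over Tori and Homogeneous Spaces}
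\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fibration theorem for rational points, with Brauer--Manin obstruction, for every rationally connected fibration that is split in codimension one over a homogeneous space of a connected linear group, provided that the stabilizers have a solvable group of components. Demeio obtained it for equivariant fibrations over quasi-trivial tori. Already over these tori, the removal of equivariance answers a question of Wittenberg.

The proof takes Demeio's solvable descent as an input. Over a torus, descent lets us approach the boundary only in directions that are generic for the Newton polytope of a branch locus, and there the fibration acquires local sections. Over a reductive group, we use the family of maximal tori parametrized by the Lie algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
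\tableofcontents

\section{Introduction}\label{Sec1}

This paper establishes a fibration theorem over homogeneous spaces (Theorem \ref{Thm:main}). Let $K$ be a number field. By a \emph{fibration} we mean a dominant morphism between smooth rationally connected $K$-varieties whose generic fiber is rationally connected. It is \emph{split in codimension one} if its fiber over each point of codimension one contains a non-empty geometrically integral open subscheme. For a smooth rationally connected variety $V$ we write
\[
V^{\BM}:=V(K_\Omega)^{\Br_{ur}V}.
\]
Colliot-Th\'el\`ene conjectures that $V(K)$ is dense in $V^{\BM}$. Our fibration theorem gives:

\begin{theorem}\label{Thm:CT}
Let $Y$ be a homogeneous space of a connected linear algebraic group over $K$, whose geometric stabilizers have a solvable group of components. Let $f:X\to Y$ be a fibration that is split in codimension one. If $X_y(K)$ is dense in $X_y^{\BM}$ for all $y$ in a Hilbertian subset of $Y(K)$, then $X(K)$ is dense in $X^{\BM}$.
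\end{theorem}

No group is required to act on $X$, and nothing is assumed about the way $f$ degenerates at the boundary of $Y$. For instance:

\begin{corollary}\label{Cor:Pn}
Let $\Delta\subset\PP^n_K$ be a hypersurface which over $\oK$ is a union of linearly independent hyperplanes, such as the zero locus of the norm form of an extension of degree $n+1$. Let $f:X\to\PP^n_K$ be a fibration that is split in codimension one outside $\Delta$. If $X_y(K)$ is dense in $X_y^{\BM}$ for all $y$ in a Hilbertian subset of $\PP^n(K)$, then $X(K)$ is dense in $X^{\BM}$.
\end{corollary}

The case $n=1$ is the theorem of Harpaz, Wei and Wittenberg \cite{HWW22} on fibrations of rank at most $2$. Here are two explicit families, in which the degrees in $t$ are arbitrary.

\begin{corollary}\label{Cor:examples}
Colliot-Th\'el\`ene's conjecture holds for the smooth loci of the following affine hypersurfaces.
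\begin{enumerate}[label={\rm(\roman*)}]
\item $\Tr_{E/K}(tx^2)=P(t)$. Here $t$ and $x$ range over a cubic \'etale $K$-algebra $E$, and $P$ is any non-zero polynomial function on $E$.
\item $y^2-a(t)z^2=N(t)P(t,x)$. Here $t$ ranges over an \'etale or central simple $K$-algebra with (reduced) norm $N$, the polynomial $a$ is non-zero, and $P$ is monic of degree $4$ in $x$, with discriminant non-zero and coprime to $a$.
\end{enumerate}
\end{corollary}

\medskip

{\bf The fibration method.} The aim of the method is to prove, for a fibration $f:X\to Y$ and a Hilbertian subset $\cH\subset Y(K)$, that
\begin{equation}\label{Eq:star}
X^{\BM}=\overline{\bigcup_{y\in\cH}X_y^{\BM}}. \tag{$\star$}
\end{equation}
(We always take $\cH$ inside a dense open subset over which the fibers are smooth and rationally connected.) For fibrations split in codimension one, the closest earlier results concern the following cases:
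\begin{itemize}
\item $Y$ is an affine space, by Harari \cite{Har94,Har97};
\item $Y$ is a torus of dimension one, by Harpaz, Wei and Wittenberg \cite{HWW22}, from which split tori follow by induction;
\item $Y$ is a quasi-trivial torus and $f$ has a rational section over $\oK$, by Harpaz and Wittenberg \cite[Th\'eor\`eme 4.2]{HW20};
\item $Y$ is a quasi-trivial torus and $f$ is equivariant under a torus surjecting onto $Y$, by Demeio \cite[Main Theorem]{Dem26}, with archimedean points taken up to connected components.
\end{itemize}
Demeio deduced from the last case descent along solvable covers and the solution of the Grunwald problem for solvable groups, up to the Brauer--Manin obstruction. Equivariant fibrations over other homogeneous spaces are likewise governed by descent theorems, for which see \cite{HW24,Lin}.

In his ICM address, Wittenberg asked whether the rational section can be dispensed with in the third case \cite[Question 2.4]{Wit22}. Demeio's theorem answers this for equivariant fibrations. Theorem \ref{Thm:CT} answers it affirmatively in general. It follows from:

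\begin{theorem}[Main Theorem]\label{Thm:main}
Let $Y$ be a homogeneous space of a connected linear algebraic group over a number field $K$, whose geometric stabilizers have a solvable group of components. Let $f:X\to Y$ be a fibration that is split in codimension one. Then, for every Hilbertian subset $\cH\subset Y(K)$,
\[
X(K_\Omega)^{\Br_{ur}X}=\overline{\bigcup_{y\in\cH}X_y(K_\Omega)^{\Br_{ur}X_y}}.
\]
\end{theorem}

In particular $Y$ may be any torus or any connected linear group, and the approximation is complete at the archimedean places. Theorem \ref{Thm:main} contains the Main Theorem of \cite{Dem26}. It does not give a new proof of that theorem, since we use Demeio's solvable descent.

We have not been able to remove the two remaining hypotheses. Without splitness, the case $Y=\A^1$ is the general fibration problem over the line studied in \cite{HW16,HWW22}. Without solvability, the case $X=Y=\mathrm{SL}_n/H$ would solve the inverse Galois problem. For arbitrary stabilizers we do determine the right-hand side of \eqref{Eq:star} in terms of a finite \'etale descent on $X$, when $y$ ranges over a dense open subset: see Theorem \ref{Thm:arbitrary}.

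\medskip

{\bf Outline of the paper and strategy of the proof.}
Section \ref{Sec2} fixes the terminology, and Section \ref{Sec3} states the three arithmetic theorems that we use.

In Section \ref{Sec4} we call $Y$ a \emph{good base} if \eqref{Eq:star} holds for all fibrations over $Y$ that are split in codimension one. We show that this property passes along towers and descends along torsors.

Sections \ref{Sec5} and \ref{Sec6} treat tori. A quasi-trivial torus is open in an affine space, and Harpaz and Wittenberg make the fibers over the boundary split by pulling back along a norm map. This works when those fibers are split by a constant field extension. In general they are split only by some ramified cover of the boundary divisor, over which one has no control. Our remedy is to change the boundary. Take any multisection of $f$, \'etale outside $g=0$. In the direction of a cocharacter that singles out a vertex of the Newton polytope of $g$, the function $g$ is a monomial times a unit, so the multisection is dominated there by a Kummer cover. Abelian descent removes the Kummer cover. Descent under a torus then replaces the base by a quasi-trivial torus whose boundary divisors all lie in such directions, and Harari's theorem applies.

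In Section \ref{Sec7} we pass to a reductive group $G$, by means of the centralizers of the regular elements of its Lie algebra. They form a variety that is fibered in tori over an affine space and that maps to $G$ with a rational section.

Section \ref{Sec8} deduces Theorem \ref{Thm:main} and its consequences.

\medskip

\paragraph{Concept map.} Each arrow indicates that the goodness of one class of bases is used to prove that of the next.
\[
\begin{tikzcd}[column sep=huge,row sep=large]
\text{affine spaces} \arrow[r,"\text{Sections \ref{Sec5}, \ref{Sec6}}","\text{descent}"'] & \text{tori} \arrow[d,"\text{Section \ref{Sec7}}"',"\text{centralizers}"]\\
\text{Theorem \ref{Thm:main}} & \text{linear groups} \arrow[l,"\text{Section \ref{Sec8}}"',"\text{descent}"]
\end{tikzcd}
\]

\section{Notation and terminology}\label{Sec2}

A \emph{variety} is a separated scheme of finite type over a field. We call it \emph{rationally connected} if it is smooth and geometrically integral, and its smooth compactifications are geometrically rationally connected. We put $\Gamma_K:=\Gal(\oK/K)$.

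\subsection{Arithmetic}

\paragraph{Brauer--Manin sets.} Let $V$ be a rationally connected $K$-variety. We give $V(K_\Omega):=\prod_vV(K_v)$ the product topology. The group $\Br_{ur}V$ is the Brauer group of a smooth compactification of $V$, and is finite modulo constants. We use the following standard facts, for which see \cite{CTS21}.
\begin{enumerate}[label=(B\arabic*)]
\item The set $V^{\BM}$ is open and closed in $V(K_\Omega)$.
\item Every morphism $V'\to V$ of rationally connected varieties maps $V'^{\BM}$ into $V^{\BM}$.
\item If $V'\to V$ has a rational section, the image of $V'^{\BM}$ is dense in $V^{\BM}$.
\end{enumerate}
For an open immersion, (B3) follows from (B1) and the implicit function theorem. The general case then follows by applying (B2) to the section.

\medskip

\paragraph{Hilbertian sets.} Let $U\subset Y$ be a dense open subset of an integral variety, and let $W_i\to U$ be finitely many integral finite \'etale covers. The set of $y\in U(K)$ over which all the $W_i$ have connected fiber is a \emph{Hilbertian} subset of $Y(K)$. The set $U(K)$ is an example.

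\subsection{Geometry}

\paragraph{Fibrations.} Given a fibration $f:X\to Y$, we call a dense open $U\subset Y$ \emph{admissible} if all fibers of $f$ over $U$ are rationally connected. Such $U$ exist, by spreading out a smooth compactification of the generic fiber and applying \cite[IV.3.11]{Kol96}. Hilbertian sets are taken inside admissible opens.

By the theorem of Graber, Harris and Starr \cite[Corollary 1.3]{GHS03}, a composite of fibrations is a fibration. For the same reason, the pullback of a smooth fibration along a dominant morphism of rationally connected varieties is a smooth fibration.

\medskip

\paragraph{Split fibers.} A morphism $f:X\to Y$ is \emph{split at} a scheme-theoretic point $y\in Y$ if there is an open $X^0\subset X$ on which $f$ is smooth and whose fiber $X^0_y$ is geometrically integral (in particular, non-empty). A fibration is split at the generic point. At points of codimension one it is flat, so this definition agrees there with the one in the introduction, which is due to Skorobogatov \cite{Sko96}.

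\begin{lemma}\label{Lem:split}
Let $f:X\to Y$ be a fibration.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $f$ is split at $y$, then any base change $X\times_YY'\to Y'$ is split at all points above $y$.
\item If $f$ is split in codimension one, it is split at every point outside some closed subset $Z\subset Y$ of codimension at least $2$.
\item If $f$ and a fibration $p:Y\to B$ are split in codimension one, so is $p\circ f$.
\item Suppose that $f$ is proper and that $y$ has codimension one. If the generic fiber has a point over the completion of $K(Y)$ at $y$, then $f$ is split at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) is clear. If $f$ is split at $y$, it is split on a dense open subset of $\overline{\{y\}}$ by \cite[9.7.7]{EGA4}. To get (ii), apply this to the generic point of $Y$, and then to the finitely many points of codimension one outside the resulting open set.

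For (iii), let $\beta\in B$ have codimension one. Choose $Y^0\subset Y$ as in the definition of splitness of $p$ at $\beta$, and let $\xi$ be the generic point of $Y^0_\beta$. By flatness, $\xi$ has codimension one in $Y$. Choose $X^0\subset X$ similarly for $f$ and $\xi$, and let $\zeta$ be the generic point of $X^0_\xi$. Then $p\circ f$ is smooth at $\zeta$, and $\kappa(\beta)$ is algebraically closed in $\kappa(\zeta)$. So, in the fiber over $\beta$ of the smooth locus of $p\circ f$, the connected component of $\zeta$ is geometrically integral.

For (iv), let $R$ be the completed local ring of $Y$ at $y$. By properness, the given point extends to a section of $X_R\to\Spec R$. As $X_R$ is regular, this section lies in the smooth locus \cite[3.1, Proposition 2]{BLR90}. The fiber over $y$ of the smooth locus therefore has a rational point, and the connected component of this point is geometrically integral.
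\end{proof}

\paragraph{Descent types.} Following \cite{HW24}, a \emph{finite descent type} on a rationally connected variety $X$ is a connected finite \'etale cover $\bar X'\to X_{\oK}$ such that $\oK(\bar X')/K(X)$ is Galois. It is \emph{solvable} if $\Aut(\bar X'/X_{\oK})$ is, and \emph{rationally connected} if $\bar X'$ is. A \emph{model} of $\bar X'$ is a finite \'etale cover $X'\to X$ such that $X'_{\oK}\cong\bar X'$ over $X_{\oK}$. The models are the normalizations of $X$ in the fixed fields of those closed subgroups of $\Gal(\oK(\bar X')/K(X))$ that map isomorphically onto $\Gamma_K$.

\section{Arithmetic ingredients}\label{Sec3}

The first ingredient is the fibration method over the affine line.

\begin{theorem}[Harari]\label{Thm:Harari}
Let $f:X\to\PP^1_K$ be a fibration with $X$ proper, split at every closed point of $\A^1_K$, and let $U\subset\PP^1_K$ be admissible. Then $\bigcup_{y\in U(K)}X_y^{\BM}$ is dense in $X^{\BM}$.
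\end{theorem}

This goes back to \cite{Har94,Har97}, together with \cite{GHS03}. For this form see \cite[Sections 4 and 6]{HWW22}, where the non-split locus is allowed to have degree up to $2$.

The second ingredient is descent.

\begin{theorem}\label{Thm:descent}
Let $X$ be a rationally connected $K$-variety. Then
\[
X^{\BM}=\overline{\bigcup_{X'}\im\left(X'^{\BM}\to X^{\BM}\right)}
\]
in each of the following two cases:
\begin{enumerate}[label={\rm(\alph*)}]
\item $X'$ ranges over the twists of a given torsor over $X$ under a connected linear algebraic $K$-group;
\item $X'$ ranges over the models of a given rationally connected solvable finite descent type on $X$.
\end{enumerate}
\end{theorem}

Case (a) is due to Harpaz and Wittenberg for tori \cite[Corollaire 2.2]{HW20}, and to Linh in general \cite[Section 1.1]{Lin}. Case (b) is Demeio's Solvable Descent theorem \cite[Section 4]{Dem26}. It is the only result of \cite{Dem26} that we use.

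The third ingredient is due to Sansuc \cite{San81} and Borovoi \cite{Bor96}.

\begin{theorem}\label{Thm:Borovoi}
Let $Y$ be a homogeneous space of a connected linear algebraic $K$-group, with connected geometric stabilizers. If $Y^{\BM}\neq\emptyset$, then $Y(K)\neq\emptyset$.
\end{theorem}

\section{Reductions}\label{Sec4}

This section collects the formal properties of \eqref{Eq:star}. The inclusion $\supset$ in \eqref{Eq:star} always holds, by (B1) and (B2).

\begin{lemma}\label{Lem:Hilbert}
Let $f:X\to Y$ be a fibration.
\begin{enumerate}[label={\rm(\roman*)}]
\item If \eqref{Eq:star} holds for one Hilbertian set, it holds for all of them.
\item Let $X_0\subset X$ and $Y_0\subset Y$ be dense opens with $f(X_0)\subset Y_0$. Then \eqref{Eq:star} holds for $f$ if and only if it holds for $X_0\to Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we follow Ekedahl \cite{Eke90}. Let $\cH$ be a Hilbertian set, defined by covers of $U$, and let $W\to U$ be an integral Galois \'etale cover dominating them, with group $\Gamma$. Let $\mathcal N\subset X^{\BM}$ be a non-empty open subset of $X(K_\Omega)$ defined by conditions at a finite set of places $S$. By (B1), it suffices to find a non-empty open $\mathcal N'\subset\mathcal N$ such that $Y(K)\cap f(\mathcal N')\subset\cH$.

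As $K(X)/K(Y)$ is regular, the pullback of $W$ to $f^{-1}(U)$ is still integral. Let $C\subset\Gamma$ be a conjugacy class. By Chebotarev's theorem, the Lang--Weil estimates and Hensel's lemma, there are infinitely many places $v$ for which some point of $f^{-1}(U)(K_v)$ has a decomposition group meeting $C$. This is an open condition on the point. Define $\mathcal N'$ by imposing it for every $C$, at distinct places outside $S$. If $y\in Y(K)\cap f(\mathcal N')$, then $y\in U(K)$ and the decomposition group of $y$ meets every conjugacy class. By Jordan's lemma it equals $\Gamma$, so $y\in\cH$.

For (ii), take $\cH=U(K)$ with $U$ admissible for both fibrations, and apply (B3) to $X_0\subset X$ and to each $(X_0)_y\subset X_y$.
\end{proof}

We may thus say that $f$ \emph{satisfies} \eqref{Eq:star} without specifying $\cH$.

\begin{definition}
A rationally connected $K$-variety $Y$ is a \emph{good base} if every fibration over $Y$ that is split in codimension one satisfies \eqref{Eq:star}.
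\end{definition}

It is enough to test smooth fibrations, because replacing $X$ by the smooth locus of $f$ affects neither splitness nor \eqref{Eq:star}. If $Y^{\BM}=\emptyset$, then $Y$ is good by (B2).

\begin{lemma}\label{Lem:cover}
Let $f:X\to Y$ be a smooth fibration and let $(\pi_i:Y_i\to Y)_i$ be one of the following families:
\begin{enumerate}[label={\rm(\alph*)}]
\item the twists of a torsor under a connected linear algebraic $K$-group;
\item the models of a rationally connected solvable finite descent type $\bar Y'$;
\item a single morphism with a rational section, whose source is rationally connected.
\end{enumerate}
If all the pullbacks $X_i:=X\times_YY_i\to Y_i$ satisfy \eqref{Eq:star}, then so does $f$. In cases {\rm(a)} and {\rm(b)}, if all the $Y_i$ are good bases, then so is $Y$.
\end{lemma}

\begin{proof}
We claim that the images of the sets $X_i^{\BM}$ have dense union in $X^{\BM}$. In case (a) this is Theorem \ref{Thm:descent}(a), and in case (c) it is (B3).

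In case (b), the variety $\bar X':=X_{\oK}\times_{Y_{\oK}}\bar Y'$ is rationally connected by \cite{GHS03}. Since $K(X)/K(Y)$ is regular, the extension $\oK(\bar X')/K(X)$ is Galois, and restriction identifies its group with $\Gal(\oK(\bar Y')/K(Y))$, compatibly with the maps to $\Gamma_K$. So $\bar X'$ is a solvable finite descent type whose models are exactly the $X_i$. The claim is then Theorem \ref{Thm:descent}(b).

Now let $U$ be admissible for $f$. Then $\pi_i^{-1}(U)$ is admissible for $X_i\to Y_i$. For each rational point $y'$ of this open set, the projection $X_i\to X$ identifies $(X_i)_{y'}$ with $X_{\pi_i(y')}$. Together with the claim, this proves the first assertion. In cases (a) and (b) the $\pi_i$ are flat, so they preserve splitness in codimension one by Lemma \ref{Lem:split}(i). This proves the second.
\end{proof}

\begin{lemma}\label{Lem:tower}
Let $p:Y\to B$ be a fibration that is split in codimension one. Suppose that $B$ is a good base, and that $Y_b$ is a good base for all rational points $b$ of a dense open subset of $B$. Then $Y$ is a good base.
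\end{lemma}

\begin{proof}
Let $f:X\to Y$ be a smooth fibration, split in codimension one. Let $U$ be admissible for $f$, and let $Z$ be as in Lemma \ref{Lem:split}(ii). Choose $B_0\subset B$, admissible for $p$ and for $p\circ f$, so small that for all $b\in B_0(K)$ the fiber $Y_b$ is a good base, meets $U$, and meets $Z$ in codimension at least $2$. For such $b$, the morphism $X_b\to Y_b$ is a fibration split in codimension one, so
\[
X_b^{\BM}\subset\overline{\bigcup_{y\in U(K)}X_y^{\BM}}.
\]
By Lemma \ref{Lem:split}(iii) and the goodness of $B$, the union of these sets $X_b^{\BM}$ is dense in $X^{\BM}$.
\end{proof}

We recover the form of Harari's theorem that we need.

\begin{corollary}\label{Cor:affine}
Affine spaces are good bases.
\end{corollary}

\begin{proof}
For $\A^1$, compactify the fibration and apply Theorem \ref{Thm:Harari} and Lemma \ref{Lem:Hilbert}(ii). Then argue by induction, applying Lemma \ref{Lem:tower} to a projection $\A^n\to\A^1$.
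\end{proof}

\section{Local sections at the toric boundary}\label{Sec5}

Here we construct the local sections on which the proof for tori rests. Let $T$ be a $K$-torus, with geometric character lattice $M$ and cocharacter lattice $M^\vee$. We write $\chi^m$ for the function on $T_{\oK}$ given by $m\in M$. For a ring $R$ we put $R((s)):=R[[s]][1/s]$. Given a finite set $\Sigma\subset M\smallsetminus\{0\}$, we call $w\in M^\vee$ \emph{$\Sigma$-generic} if $\langle m,w\rangle\neq0$ for all $m\in\Sigma$.

\begin{proposition}\label{Prop:sections}
Let $f:X\to T$ be a dominant morphism of $K$-varieties. There exist an integer $n\geq1$ and a finite set $\Sigma\subset M\smallsetminus\{0\}$ with the following property. For every $c\in T(K)$ and every $\Sigma$-generic $w\in M^\vee$, there is a finite extension $L\subset\oK$ of $K$, splitting $T$, such that the point
\[
c\cdot\bigl(t\cdot w(s)\bigr)^n\in T\bigl(\kappa((s))\bigr)
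\]
lifts to $X(\kappa((s)))$ for every field $\kappa\supset L$ and every $t\in T(\kappa)$.
\end{proposition}

It matters that $n$ and $\Sigma$ do not depend on $c$, and that $L$ does not depend on $t$. The proof is a variant of the Abhyankar--Jung argument for expanding an algebraic function in fractional power series at a vertex of a Newton polytope; compare \cite{McD95,GP00}.

\begin{proof}
Choose a closed point of the generic fiber of $f$, of degree $e$, and spread it out. This gives a non-zero function $g\in K[T]$, a finite \'etale cover $W$ of $T_g:=\{g\neq0\}$ of degree $e$, and a $T$-morphism $W\to X$. Write $g=\sum_{m\in A}g_m\chi^m$, with $A\subset M$ finite and all $g_m\in\oK^*$. We put
\[
n:=e!,\qquad \Sigma:=\{m-m' : m,m'\in A,\ m\neq m'\}.
\]

Fix $c$ and a $\Sigma$-generic $w$. Let $L$ be a finite extension of $K$ splitting $T$, to be enlarged once below. Let $R:=L[M]$ be the coordinate ring of $T_L$, and $\tau\in T(R)$ the tautological point. The function $m\mapsto\langle m,w\rangle$ attains its minimum on $A$ at a single element $m_0$. Hence
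\[
g\bigl(c\,\tau\,w(s)\bigr)\ \in\ g_{m_0}\,\chi^{m_0}(c)\,\chi^{m_0}\,s^{\langle m_0,w\rangle}\cdot\bigl(1+sR[s]\bigr),
\]
which consists of units of $R((s))$. So $c\,\tau\,w(s)$ is an $R((s))$-point of $T_g$. The pullback of $W$ along it is a finite \'etale cover $W_1$ of $\Spec R((s))$, of degree $e$.

The ring $R[[s]]$ is a regular domain containing $\mathbb Q$. The ramification indices of $W_1$ along $s=0$ are at most $e$, so they divide $n$. By Abhyankar's lemma and purity of the branch locus \cite[Expos\'e X, \S3]{SGA1}, the pullback of $W_1$ under $s\mapsto s^n$ extends to a finite \'etale cover $W_2$ of $\Spec R[[s]]$.

The restriction of $W_2$ to $s=0$ is a finite \'etale cover of $T_L$ of degree $e$. Its geometric monodromy is a homomorphism from $\pi_1(T_{\oK})\cong\widehat\Z^{\dim T}$ to the symmetric group on $e$ letters, and is therefore trivial on $n\,\pi_1(T_{\oK})$. So the pullback of this cover under $[n]:T_L\to T_L$ has a section over $\oK$. All the above constructions commute with finite extensions of $L$, and we enlarge $L$ so that the section is defined over it.

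Let $W_3$ be the pullback of $W_2$ under the endomorphism of $R[[s]]$ that fixes $s$ and acts on coefficients by $[n]^*$. We have just seen that $W_3$ has a section modulo $s$. Since $W_3$ is finite \'etale and $R[[s]]$ is $s$-adically complete, it has a section. After inverting $s$, this says that
\[
c\,\tau^n\,w(s^n)=c\,\bigl(\tau\,w(s)\bigr)^n
\]
lifts to $W(R((s)))$, and hence to $X(R((s)))$.

Finally, a point $t\in T(\kappa)$ is a homomorphism of $L$-algebras $R\to\kappa$ sending $\tau$ to $t$. Applied to coefficients, it gives a homomorphism $R((s))\to\kappa((s))$, which carries the lift just found to the desired one.
\end{proof}

\begin{lemma}\label{Lem:generate}
For every finite $\Sigma\subset M\smallsetminus\{0\}$, the group $M^\vee$ is generated by finitely many $\Sigma$-generic cocharacters.
\end{lemma}

\begin{proof}
A lattice is not covered by finitely many hyperplanes, so there is a $\Sigma$-generic $w_0$. Let $(e_j)$ be a basis of $M^\vee$. For large $N$ all the $Nw_0+e_j$ are $\Sigma$-generic, and together with $w_0$ they generate $M^\vee$.
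\end{proof}

\section{Fibrations over tori}\label{Sec6}

We now prove the Main Theorem for tori.

\begin{theorem}\label{Thm:tori}
Every $K$-torus $T$ is a good base.
\end{theorem}

\begin{proof}
Let $f:X\to T$ be a smooth fibration, split in codimension one. Take $n$ and $\Sigma$ as in Proposition \ref{Prop:sections}, and take $\Sigma$-generic generators $w_1,\ldots,w_r$ of $M^\vee$ by Lemma \ref{Lem:generate}. We perform two descents and then extend the fibration to an affine space.

\smallskip

{\em Step 1: the Kummer cover.} The cover $[n]:T_{\oK}\to T_{\oK}$ is a rationally connected finite descent type with abelian group $T[n]$. Its models are the twists of $[n]:T\to T$ by cocycles with values in $T[n]$. Each model $\pi:T'\to T$ is thus a principal homogeneous space of $T$, with $\pi(t\cdot y)=t^n\pi(y)$.

If $T'(K)=\emptyset$, then $T'^{\BM}=\emptyset$ by Theorem \ref{Thm:Borovoi}, and the pullback of $f$ to $T'$ satisfies \eqref{Eq:star} trivially. Otherwise, the choice of a rational point identifies $\pi$ with the map $T\to T$, $t\mapsto c\,t^n$, for some $c\in T(K)$. By Lemma \ref{Lem:cover}(b), it suffices to prove \eqref{Eq:star} for the pullback of $f$ along each of these maps. We fix $c$ from now on.

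\smallskip

{\em Step 2: the quasi-trivial torus.} Choose a finite Galois extension $L/K$, with group $\Gamma$, which contains the fields that Proposition \ref{Prop:sections} attaches to the pairs $(c,w_1),\ldots,(c,w_r)$. Put
\[
Q:=(R_{L/K}\G_m)^r\ \subset\ \mathbf A:=(R_{L/K}\A^1)^r\cong\A_K^{r[L:K]}.
\]
Over $L$, the space $\mathbf A$ has coordinates $z_{i,\sigma}$ with $1\leq i\leq r$ and $\sigma\in\Gamma$, which $\Gamma$ permutes freely, and $Q$ is the locus where none of them vanishes. The cocharacter lattice of $Q$ is $\Z[\Gamma]^r$. The $\Gamma$-equivariant map $\Z[\Gamma]^r\to M^\vee$ sending the $i$-th generator to $w_i$ defines a homomorphism of $K$-tori
\[
\phi:Q\to T,\qquad \phi(z)=\prod_{i,\sigma}(\sigma w_i)(z_{i,\sigma}).
\]
It is surjective on cocharacters. Hence it is surjective and its kernel is a torus.

We view $\phi$ as a torsor under this kernel. Each twist of it is a principal homogeneous space of $Q$, mapping equivariantly to $T$. By Hilbert's Theorem 90, each twist is therefore of the form $Q\to T$, $z\mapsto a\,\phi(z)$, with $a\in T(K)$. By Lemma \ref{Lem:cover}(a), it suffices to prove \eqref{Eq:star}, for each $a$, for the pullback $f':X'\to Q$ of $f$ along
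\[
\psi:Q\to T,\qquad\psi(z):=c\,\bigl(a\,\phi(z)\bigr)^n.
\]
As $\psi$ is smooth, $f'$ is a smooth fibration split in codimension one.

\smallskip

{\em Step 3: the boundary.} By the theorems of Nagata and Hironaka, $X'$ is a dense open subset of a smooth variety $X''$ such that $f'$ extends to a proper morphism $f'':X''\to\mathbf A$. We claim that $f''$ is split in codimension one. This holds over $Q$, because it holds for $f'$.

The complement of $Q$ in $\mathbf A$ consists of $r$ integral divisors $D_1,\ldots,D_r$, where $(D_i)_L$ is the union of the hyperplanes $z_{i,\sigma}=0$ for $\sigma\in\Gamma$. Fix $i$. The generic point of $D_i$ has $[L:K]$ preimages under the \'etale cover $\mathbf A_L\to\mathbf A$. So the completion of $K(Q)$ at $D_i$ coincides with the completion of $L(Q)$ at $z_{i,1}=0$. This is $\kappa((s))$, where
\[
s:=z_{i,1},\qquad\kappa:=L\bigl(z_{j,\sigma}:(j,\sigma)\neq(i,1)\bigr).
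\]
View the generic point of $Q$ as an element of $Q(\kappa((s)))$. Its image under $\psi$ is
\[
c\,\bigl(t\,w_i(s)\bigr)^n,\qquad\text{where}\quad t:=a\prod_{(j,\sigma)\neq(i,1)}(\sigma w_j)(z_{j,\sigma})\ \in T(\kappa).
\]
By Proposition \ref{Prop:sections}, this image lifts to $X(\kappa((s)))$. In other words, the generic fiber of $f'$, and hence that of $f''$, has a point over $\kappa((s))$. By Lemma \ref{Lem:split}(iv), $f''$ is split at the generic point of $D_i$, which proves the claim.

By Corollary \ref{Cor:affine}, $f''$ satisfies \eqref{Eq:star}. By Lemma \ref{Lem:Hilbert}(ii), so does $f'$.
\end{proof}

\section{Fibrations over linear groups}\label{Sec7}

The result of this section is the following.

\begin{theorem}\label{Thm:groups}
Every connected linear algebraic $K$-group is a good base.
\end{theorem}

We parametrize maximal tori by the Lie algebra, an idea that goes back to Chevalley \cite{Che54}. What we need is that this family extends, with split fibers, across the generic points of the discriminant.

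\begin{proposition}\label{Prop:J}
Let $G$ be a connected reductive $K$-group. There exist a good base $J$ and a morphism $\pi:J\to G$ that has a rational section.
\end{proposition}

\begin{proof}
View the Lie algebra $\fg$ of $G$ as an affine space. Let $\fg^{\mathrm{reg}}\subset\fg$ be the open subset of elements whose centralizer has dimension equal to the rank of $G$. We use two facts due to Kostant \cite{Kos63}. First, $\fg\smallsetminus\fg^{\mathrm{reg}}$ has codimension at least $2$. Second, the group scheme of centralizers
\[
I:=\{(x,g)\in\fg^{\mathrm{reg}}\times G:\Ad(g)x=x\}
\]
is smooth over $\fg^{\mathrm{reg}}$ (see also \cite[\S2.1]{Ngo10}). Let $J\subset I$ be the union of the identity components of the fibers. It is an open subscheme \cite[Expos\'e VI$_{\mathrm B}$, 3.10]{SGA3}.

The projection $J\to\fg$ is smooth, and its fibers over $\fg^{\mathrm{reg}}$ are geometrically integral. Over the dense open set of regular semisimple elements, they are maximal tori. So $J\to\fg$ is a fibration split in codimension one. By Corollary \ref{Cor:affine}, Theorem \ref{Thm:tori} and Lemma \ref{Lem:tower}, $J$ is a good base.

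Let $\pi:J\to G$ be the other projection. Let $F:=K(G)$, and let $\gamma\in G(F)$ be the generic point. It is regular semisimple, so the identity component $T_\gamma$ of its centralizer is a maximal torus of $G_F$ containing $\gamma$. As $F$ is infinite, the Lie algebra of $T_\gamma$ has an $F$-point $x$ on which no root vanishes. Then $x$ is regular semisimple and $J_x=T_\gamma$. Thus $(x,\gamma)\in J(F)$ is a rational section of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:groups}]
Assume first that $G$ is reductive. Let $f:X\to G$ be a smooth fibration split in codimension one, let $Z\subset G$ be as in Lemma \ref{Lem:split}(ii), and let $\pi:J\to G$ be as in Proposition \ref{Prop:J}.

The set $\pi^{-1}(Z)$ may contain a divisor, so we move $\pi$ by a general translation, as in \cite{Kle74}. The variety
\[
\Xi:=\{(h,j)\in G\times J: h\,\pi(j)\in Z\}
\]
is isomorphic to $Z\times J$, and so has dimension at most $\dim G+\dim J-2$. Hence the fibers of $\Xi\to G$ over a dense open subset have dimension at most $\dim J-2$. Since $G$ is unirational \cite{Che54}, this open subset has a rational point $h$.

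Put $\pi_h:=h\cdot\pi$. Then $\pi_h^{-1}(Z)$ has codimension at least $2$ in $J$. By Lemma \ref{Lem:split}(i), the pullback of $f$ along $\pi_h$ is split in codimension one, so it satisfies \eqref{Eq:star}. As $\pi_h$ has a rational section, $f$ satisfies \eqref{Eq:star} by Lemma \ref{Lem:cover}(c).

In general, let $G^{\mathrm{red}}$ be the quotient of $G$ by its unipotent radical. In characteristic $0$, the fibers of the smooth morphism $G\to G^{\mathrm{red}}$ are affine spaces. We conclude by Corollary \ref{Cor:affine} and Lemma \ref{Lem:tower}.
\end{proof}

\section{Proof of Main Theorem}\label{Sec8}

Let $Y$ be a homogeneous space of a connected linear algebraic $K$-group $G$. Choose $\bar y\in Y(\oK)$, with stabilizer $\bar H\subset G_{\oK}$, and put $\bar Y':=G_{\oK}/\bar H^\circ$.

\subsection{Homogeneous spaces}

\begin{proposition}\label{Prop:connected}
If $\bar H$ is connected, then $Y$ is a good base.
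\end{proposition}

\begin{proof}
We may assume that $Y^{\BM}\neq\emptyset$. Then $Y$ has a rational point by Theorem \ref{Thm:Borovoi}, so $Y=G/H$ for a connected $K$-subgroup $H$. The twists of the $H$-torsor $G\to Y$ are principal homogeneous spaces of $G$, acting on the left. By Theorem \ref{Thm:Borovoi} again, each of them either has empty Brauer--Manin set or is isomorphic to $G$. All are therefore good bases, by Theorem \ref{Thm:groups}. Now apply Lemma \ref{Lem:cover}(a).
\end{proof}

The next lemma is well known (compare \cite{HW24}).

\begin{lemma}\label{Lem:type}
The cover $\bar Y'\to Y_{\oK}$ is a rationally connected finite descent type with group $\pi_0(\bar H)$. Its models are homogeneous spaces of $G$ with connected geometric stabilizers.
\end{lemma}

\begin{proof}
The variety $\bar Y'$ is unirational, and is a Galois \'etale cover of $Y_{\oK}$ with group $\pi_0(\bar H)$. Up to isomorphism this cover does not depend on $\bar y$, because $G(\oK)$ acts transitively. Its conjugate by $\sigma\in\Gamma_K$ is the cover attached to $\sigma\bar y$, and is thus isomorphic to it. Hence $\oK(\bar Y')/K(Y)$ is Galois.

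Let $Y'$ be a model. The action $G_{\oK}\times Y'_{\oK}\to Y'_{\oK}$ lifts the action on $Y_{\oK}$ and is the identity on $\{1\}\times Y'_{\oK}$. It is the only morphism with these properties, because its source is connected and $Y'\to Y$ is finite \'etale. It is therefore Galois-invariant, and descends to $K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:main} and \ref{Thm:CT}]
By Lemma \ref{Lem:type} and Proposition \ref{Prop:connected}, all models of $\bar Y'$ are good bases. As $\pi_0(\bar H)$ is solvable, Lemma \ref{Lem:cover}(b) shows that $Y$ is a good base. In view of Lemma \ref{Lem:Hilbert}(i), this is Theorem \ref{Thm:main}.

Under the hypothesis of Theorem \ref{Thm:CT}, the closure of $X(K)$ contains $X_y^{\BM}$ for all $y$ in a Hilbertian set. It thus contains $X^{\BM}$.
\end{proof}

With no hypothesis on the stabilizers, we still obtain the following.

\begin{theorem}\label{Thm:arbitrary}
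Let $Y$ be any homogeneous space of $G$. Let $f:X\to Y$ be a smooth fibration split in codimension one, and let $U\subset Y$ be admissible. Then
\[
\overline{\bigcup_{y\in U(K)}X_y^{\BM}}=\overline{\bigcup_{Y'}\im\left((X\times_YY')^{\BM}\to X^{\BM}\right)},
\]
where $Y'$ ranges over the models of $\bar Y'$.
\end{theorem}

\begin{proof}
Each $Y'$ is a good base, so $X\times_YY'\to Y'$ satisfies \eqref{Eq:star}. This gives the inclusion $\supset$. Conversely, let $y\in U(K)$, with stabilizer $H$. Then $Y':=G/H^\circ$ is a model with a rational point above $y$. So the inclusion $X_y\to X$ factors through $X\times_YY'$, and (B2) gives the inclusion $\subset$.
\end{proof}

Thus \eqref{Eq:star} for $f$ is equivalent to the conclusion of Theorem \ref{Thm:descent}(b) for the single descent type $X_{\oK}\times_{Y_{\oK}}\bar Y'$. Any extension of that theorem to further finite groups extends Theorem \ref{Thm:main} to the same groups of components.

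\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{Cor:Pn}]
Let $Y:=\PP^n_K\smallsetminus\Delta$, and let $G$ be the identity component of the stabilizer of $\Delta$ in $\mathrm{PGL}_{n+1}$. In suitable coordinates over $\oK$ we have $\Delta=\{x_0\cdots x_d=0\}$, so that $Y_{\oK}\cong\G_m^d\times\A^{n-d}$. The group $G_{\oK}$ contains the diagonal matrices and the maps $x_j\mapsto x_j+\lambda x_0$ for $j>d$. It therefore acts transitively on $Y_{\oK}$. By Lemma \ref{Lem:type}, the group of components of a stabilizer is a quotient of $\pi_1(Y_{\oK})$, which is abelian. So Theorem \ref{Thm:main} applies to $f^{-1}(Y)\to Y$. By Lemma \ref{Lem:Hilbert}, $f$ satisfies \eqref{Eq:star}, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:examples}]
In both cases, let $Y$ be the group of units of the algebra over which $t$ ranges. It is a connected linear group. Over $Y$ the projection to $t$ is flat, and we let $f:X\to Y$ be its smooth locus. Then $f$ is split wherever the fiber of the hypersurface is geometrically integral. By (B3), it suffices to check that Theorem \ref{Thm:CT} applies to $f$.

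In case (i), the ternary form $x\mapsto\Tr_{E/K}(tx^2)$ is non-degenerate at every point $t$ of $Y$. So all fibers are geometrically integral. Those with $P(t)\neq0$ are open subsets of smooth quadrics, which satisfy the Hasse principle and weak approximation.

In case (ii), the fiber over a point $t$ of $Y$ is geometrically integral if $a(t)\neq0$ or if $P(t,x)$ is separable. By coprimality, this covers all points of codimension one. The general fibers are Ch\^atelet surfaces, for which Colliot-Th\'el\`ene's conjecture is proven in \cite{CTSS87}.
\end{proof}

\begin{remark}
In case (i), take $P(t)=N_{E/K}(t)\bigl(\Tr_{E/K}(t)^2-2\Tr_{E/K}(t^2)\bigr)$. Over $\oK$, the hypersurface is then birational to the product of $\A^1$ with the quadric bundle of Hassett, Pirutka and Tschinkel \cite{HPT18}, whose unramified Brauer group is non-zero. So $f$ has no rational section over $\oK$. This is an instance of Wittenberg's question with a non-trivial geometric Brauer group.
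\end{remark}

\end{document}
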